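\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,left=2.9cm,right=2.9cm,top=2.6cm,bottom=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}

\title[Hermann's bound and the effective Nullstellensatz]{Between Hermann's bound and the effective Nullstellensatz}
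\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal generated in degree $d$ in $n$ variables over a field of characteristic zero. Expressing an element $g\in I$ through the generators may require a degree doubly exponential in $n$, whereas by a theorem of Hickel a singly exponential degree suffices for $g^n$. We determine what happens for the intermediate powers, up to a logarithmic factor in the second exponent: for $g^k$ an excess degree $(2d)^{n^{O(n/k)}}$ is always sufficient, and $d^{2^{\Omega(n/k)}}$ can be necessary. In particular, for every fixed $\varepsilon>0$ the Brian\c con-Skoda exponent $n$ can be replaced by $\varepsilon n$ while the degree stays singly exponential. The upper bound is a case of a uniform containment $\mathfrak c^N(I:\mathfrak c^\infty)^k\subseteq I$, valid for all ideals $\mathfrak c$ in a standard graded Cohen-Macaulay ring. Its proof rests on an effective tensor nilpotence theorem for perfect complexes, in which the same $k$ factors are used again and again to eliminate $k$ variables at a time.
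\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero, and let $I\subseteq K[x_1,\dots,x_n]$ be generated by polynomials $f_1,\dots,f_m$ of degree at most $d$. For $g\in I$, write $\rho(g)$ for the least $D$ such that
\[
 g=q_1f_1+\dots+q_mf_m,\qquad \deg(q_if_i)\leq D .
\]
Hermann \cite{Hermann} bounded the excess $\rho(g)-\deg g$ by a function doubly exponential in $n$, and Mayr and Meyer \cite{MM} showed that such growth does occur. The situation changes if $g$ may be replaced by a power. The effective Nullstellensatz of Brownawell \cite{Brownawell}, Koll\'ar \cite{Kollar} and Jelonek \cite{Jelonek} gives a singly exponential degree for a power of size $d^n$, assuming only $g\in\sqrt I$. Ein and Lazarsfeld \cite{EL} gave a geometric form of this theorem, whose sharp version was recently proved by Li, Meng, Su and Zhu \cite{LMSZ}.

When $g$ already lies in $I$, a much smaller power is enough. Berenstein and Yger conjectured that the exponent of the Brian\c con-Skoda theorem would do. After a partial result of Amoroso \cite{Amoroso}, this was proved by Hickel \cite{Hickel}: if $g$ is a product of $n$ elements of $I$, then
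\[
 \rho(g)\leq\deg g+(n+1)d^n .
\]
See \cite{EL,AW} for closely related statements and for singular varieties. The proofs pass through integral closure, and for integral closure the exponent $n$ cannot be lowered at all (Example~\ref{ex:BS}). The same exponent is responsible for the factor $n$ in the bound of Ein and Lazarsfeld, which \cite{LMSZ} shows to be superfluous. This suggests asking how much of it is needed in the membership problem.

\begin{problem}\label{prob}
Let $N(n,d,k)$ be the least integer such that $\rho(g)\leq\deg g+N(n,d,k)$ for all $f_1,\dots,f_m$ as above and all products $g$ of $k$ nonzero elements of $I$. How does $N(n,d,k)$ pass from doubly exponential growth at $k=1$ to singly exponential growth at $k=n$?
\end{problem}

We answer this up to a factor $\log n$ in the second exponent. The upper bound comes from the following theorem on saturations.

\begin{theorem}\label{thm:main}
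Let $S$ be a standard graded Cohen-Macaulay $K$-algebra of dimension $n+1\geq1$ and multiplicity $\delta$, and let $I\subseteq S$ be generated by forms of degree at most $d$, where $d\geq 1$. For $1\leq k\leq n+1$, set
\[
 N=(2d\delta)^{(3n+3)^{3\lceil (n+1)/k\rceil}} .
\]
Then every ideal $\mathfrak c\subseteq S$ satisfies
\[
 \mathfrak c^{N}\,(I:\mathfrak c^\infty)^k\subseteq I .
\]
\end{theorem}

The exponent does not depend on $\mathfrak c$. For $\mathfrak c=\sqrt I$ the assertion is a Nullstellensatz. Taking for $\mathfrak c$ the ideal of the hyperplane at infinity gives the following bound.

\begin{corollary}\label{cor:affine}
For $1\leq k\leq n+1$,
\[
 N(n,d,k)\leq(2d)^{(3n+3)^{3\lceil (n+1)/k\rceil}} .
\]
In particular, if $0<\varepsilon\leq1$ and $k=\lceil\varepsilon(n+1)\rceil$, then every $g\in I$ satisfies
\[
 \rho(g^k)\leq k\deg g+(2d)^{(3n+3)^{3\lceil1/\varepsilon\rceil}} .
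\]
\end{corollary}

Thus any fixed fraction of the Brian\c con-Skoda exponent already gives a singly exponential degree. The number of variables may also be replaced, in the second exponent, by the dimension of the zero set.

\begin{corollary}\label{cor:dimension}
Suppose that $K[x_1,\dots,x_n]/I$ has dimension $s\geq0$, and let $1\leq k\leq s+1$. If $g$ is a product of $k$ nonzero elements of $I$, then
\[
 \rho(g)\leq\deg g+(2d)^{5n^2(3s+3)^{3\lceil (s+1)/k\rceil}} .
\]
\end{corollary}

For $k=1$, better bounds depending on the dimension are known; see \cite{DFGS,MR}. Our second theorem shows that the ratio $n/k$ in Corollary~\ref{cor:affine} cannot be avoided.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For $d\geq5$ and $1\leq k\leq cn$, there are binomials of degree at most $d$ in $n$ variables and a linear form $g$ in the ideal they generate such that
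\[
 \rho(g^k)\geq k+d^{\,2^{cn/k}} .
\]
\end{theorem}

Together, these results give an absolute constant $C$ such that
\begin{equation}\label{eq:twosided}
 c\,\frac nk\ \leq\ \log_2\log_d N(n,d,k)\ \leq\ C\,\frac nk\,\log n
 \qquad(d\geq5,\ 1\leq k\leq cn).
\end{equation}
So the least power that guarantees a bound $d^{\,n^{O(1)}}$ is $\Omega(n/\log n)$, and is at most $\varepsilon n$ for any fixed $\varepsilon>0$ and large $n$. We do not know whether the factor $\log n$ in \eqref{eq:twosided} is necessary. Because of this factor, our upper bound improves on Hermann's only when $k$ exceeds a constant multiple of $\log n$. At $k=n$ it is weaker than Hickel's.

The lower bound is a short tensor power argument applied to the examples of Mayr and Meyer. The main work lies in the upper bound. A torsion element of a module, multiplied by a controlled power of the element that kills it, vanishes locally on a modification $Y$ that flattens the module. It therefore comes from a class in $H^1(Y,\cK)$ for a vector bundle $\cK$. A product of $k$ such classes lies in $H^k(Y,\cK^{\otimes k})$, which is supported in codimension greater than $k$. When $k$ is the dimension, this is the familiar cohomological reason for theorems of Brian\c con-Skoda type; compare \cite{EL,MMRS}. The new observation is that the $k$ factors have not been used up. Their classes are again torsion classes, now in the complex $R\Gamma(Y,\cK)$, and vanishing theorems bound the size of this complex. We restrict it to a thick complete intersection of codimension $k$, project to a space with $k$ fewer variables, and repeat the argument with the same factors. The complex has cohomology above the degree in which the classes lie, so the induction has to be carried out for complexes instead of modules. The outcome is Theorem~\ref{thm:tensor}, an effective relative of the tensor nilpotence theorem of Hopkins and Neeman \cite{Hopkins,Neeman}.

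Section~\ref{sec:2} treats flattening, direct images and monic cuts. Section~\ref{sec:3} proves Theorem~\ref{thm:main}. Section~\ref{sec:4} deduces Corollaries~\ref{cor:affine} and~\ref{cor:dimension}, and Section~\ref{sec:5} proves Theorem~\ref{thm:lower}.

\section{Flattening, direct images, and monic cuts}\label{sec:2}

This section prepares the three parts of the inductive step. We first show that torsion elements die on a flattening after a singly exponential number of steps. We then bound the direct images of the resulting syzygy bundle. Finally, we detect cohomology with small support on a complete intersection of bounded degree.

Throughout the section, $K$ is algebraically closed of characteristic zero, $A=K[x_1,\dots,x_e]$ with $e\geq1$, and $X=\Spec A\subset\PP^e$.

\begin{definition}\label{def:size}
A bounded complex of finite free $A$-modules has \emph{size at most $\beta$} if the sum of the ranks of its terms is at most $\beta$ and, in suitable bases, all entries of its differentials have degree at most $\beta$.
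\end{definition}

\subsection{Flattening a matrix}\label{subsec:flat}

Let $\beta\geq2^e$ be an integer. Let $\partial\colon A^a\to A^b$ be a matrix of rank $r$ with $a,b\leq\beta$, whose entries have degree at most $\beta$. Homogenize it to a map $\cO^a\to\cO(\beta)^b$ on $\PP^e$. Let $\mathfrak a$ be the ideal sheaf of its $r\times r$ minors, with $\mathfrak a=\cO$ if $r=0$.

Let $\overline W\to\PP^e$ be the normalized blow-up of $\mathfrak a$, and write $\mathfrak a\cO_{\overline W}=\cO(-F)$. Choose a projective resolution of singularities $\overline Y\to\overline W$. We denote by $W$ and $Y$ the preimages of $X$, by $\pi$ the map from $\overline Y$ to $\PP^e$ or from $Y$ to $X$, and by $H$ any pullback of the hyperplane class.

Locally on $\overline W$, one minor generates $\mathfrak a\cO_{\overline W}$. By Cramer's rule, the $r$ columns of this minor form a basis of the image $\cB$ of $\cO^a\to\cO(\beta H)^b$. We thus have an exact sequence of vector bundles
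\begin{equation}\label{eq:KB}
 0\longrightarrow\cK\longrightarrow\cO^a\longrightarrow\cB\longrightarrow0 .
\end{equation}
We use the same letters for the pullbacks to $\overline Y$. The map $\cB\to\cO(\beta H)^b$ remains injective there, being generically injective.

\begin{lemma}\label{lem:valuative}
Let $\theta$ be an endomorphism of the $A$-module $M=\coker\partial$, and let $\mu\in M$ be killed by some power of $\theta$. Put $N_0=\beta+\beta^{2e}$. Then every representative $v\in A^b$ of $\theta^{N_0}\mu$ belongs to $H^0(Y,\cB)$.
\end{lemma}

\begin{proof}
We first recall the estimate of \cite{EL} for the coefficients of $F$. Put $D=\beta^2\geq r\beta$. The divisor $G=DH-F$ on $\overline W$ is globally generated, and ample over $\PP^e$. Hence
\[
 D^e\geq (DH)^e-G^e=\sum_{i=0}^{e-1}F\cdot(DH)^i\cdot G^{e-1-i}.
\]
Every component of $F$ contributes a nonnegative amount to every summand. A component $E$ whose image in $\PP^e$ has dimension $i$ satisfies $E\cdot H^i\cdot G^{e-1-i}\geq1$. Thus all coefficients of $F$ are at most $\beta^{2e}$.

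The module $M$ has rank at most $\beta$, so $\theta^\beta\mu$ vanishes at the generic point of $X$. Let $V$ be the local ring of $W$ at a prime divisor $E$. By the Smith normal form, the length of the torsion submodule of $M\otimes V$ is the coefficient of $E$ in $F$. This submodule is stable under $\theta$ and contains $\theta^\beta\mu$. Therefore $\theta^{N_0}\mu$ vanishes in $M\otimes V$.

It follows that $v$ is a rational section of $\cB$ on $W$ which is regular in codimension one. Since $W$ is normal and $\cB$ is locally free, $v$ is regular on $W$, and hence on $Y$.
\end{proof}

\subsection{Direct images of the syzygy bundle}

We have no useful bound for the complexity of $Y$ itself. Only the direct images in the next lemma will be needed.

\begin{lemma}\label{lem:size}
For $1\leq j<e$, the object $R\Gamma(Y,\cK^{\otimes j})$ of $D(A)$ is represented by a bounded complex of finite free modules of total rank at most $\beta^{8e}$, whose differentials have entries of degree at most $e$.
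\end{lemma}

\begin{proof}
We may assume $\cK\neq0$. Write $h^*$ for the total dimension of hypercohomology, and put $\cF=R\pi_*\cK^{\otimes j}$ on $\PP^e$. By Beilinson's theorem \cite{Beilinson}, $\cF$ is represented by a complex of sums of the bundles $\cO(-p)$, $0\leq p\leq e$, in which $\cO(-p)$ occurs $h^*(\cF\otimes\Omega^p(p))$ times altogether. On $X$ this is a free complex with entries of degree at most $e$. The Koszul complex resolves $\Omega^p(p)$ by at most $2^{e+1}$ line bundles $\cO(-i)$ with $1\leq i\leq e+1$. The total rank is therefore at most
\begin{equation}\label{eq:rank}
 (e+1)\,2^{e+1}\max_{1\leq i\leq e+1}h^*(\cF(-i)).
\end{equation}

Fix such an $i$. Put $\cE=\cK^\vee$ and $\cL=\det\cE=\det\cB$ on $\overline Y$. Both are globally generated by \eqref{eq:KB}. For $l\geq0$, set
\[
 u_l=h^*\bigl(\overline Y,\ \omega_{\overline Y}\otimes\cE^{\otimes j}\otimes\cL^{l}(iH)\bigr).
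\]
Serre duality gives $h^*(\cF(-i))=u_0$. Since $e+1$ general sections of $\cL$ have no common zero, their Koszul complex is exact, and so $u_l\leq2^{e+1}\max\{u_{l+1},\dots,u_{l+e+1}\}$. Consequently,
\begin{equation}\label{eq:u0}
 u_0\leq2^{(e+1)j}\max_{j\leq l\leq j+e}u_l .
\end{equation}

For $l\geq j$, only $H^0$ contributes to $u_l$. This is the usual proof of Griffiths' vanishing theorem. Let $q$ be the rank of $\cE$, let $p\colon\Pi\to\overline Y$ be the fibre product of $j$ copies of the bundle $\PP(\cE)$ of rank one quotients, and let $\xi$ be the sum of the $j$ tautological classes. The line bundle
\[
 \mathcal N=\cO((q+1)\xi)\otimes p^*\bigl(\cL^{l-j}(iH)\bigr)
\]
is nef. It is also big, because $\xi$ is nef and $p$-ample while $H$ is nef and big. As $Rp_*(\omega_\Pi\otimes\mathcal N)=\omega_{\overline Y}\otimes\cE^{\otimes j}\otimes\cL^l(iH)$, the Kawamata-Viehweg theorem gives the claim.

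It remains to count sections. The adjugate of a generically bijective map $\cO^q\to\cE$ embeds $\cE$ in $\cL^{\oplus q}$. A nonzero component of $\bigwedge^r\cB\to\bigwedge^r(\cO(\beta H)^b)$ embeds $\cL$ in $\cO(r\beta H)$, and hence in $\cO(\beta^2H)$. Since $\pi_*\omega_{\overline Y}=\cO(-e-1)$ and $q\leq\beta$, we obtain, for $j\leq l\leq j+e$,
\[
 u_l\leq\beta^j\,h^0\bigl(\PP^e,\cO((j+l)\beta^2+i-e-1)\bigr)
 \leq\beta^e(3e\beta^2+1)^e\leq\beta^{5e}.
\]
The last step uses $4e\leq4^e\leq\beta^2$. By \eqref{eq:rank} and \eqref{eq:u0}, the total rank is at most $(e+1)2^{(e+1)e}\beta^{5e}\leq\beta^{6e+2}\leq\beta^{8e}$.
\end{proof}

\subsection{Monic cuts}

We use the effective Nullstellensatz in the following form. If $\mathfrak b\subseteq A$ is generated in degree at most $D$, with $D\geq1$, then
\begin{equation}\label{eq:NS}
 (\sqrt{\mathfrak b})^{D^e}\subseteq\mathfrak b .
\end{equation}
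This is \cite[Corollary 1.4]{LMSZ} for $\PP^e$ and $\cO(D)$. For $D\geq3$ it is due to Koll\'ar \cite{Kollar}.

Suppose that linear coordinates have been chosen so that $A=A'[y_1,\dots,y_k]$ with $A'=K[z_1,\dots,z_{e-k}]$. By a \emph{monic system} we mean nonconstant polynomials $h_i\in A'[y_i]$, $1\leq i\leq k$, such that $y_i^{\deg h_i}$ occurs in $h_i$ with coefficient one. Here $\deg$ is the total degree. A monic system is a regular sequence, and $B=A/(h_1,\dots,h_k)$ is free over $A'$ on the monomials $y^\alpha$ with $\alpha_i<\deg h_i$. Division by the $h_i$ does not raise total degrees.

\begin{lemma}\label{lem:monic}
Let $\mathfrak b\subseteq A$ be generated in degree at most $D$, and assume $\dim V(\mathfrak b)\leq e-k$, where $0\leq k\leq e$. In general linear coordinates, $\sqrt{\mathfrak b}$ contains a monic system $h_1,\dots,h_k$ of degrees at most $D^e$, and $\mathfrak b$ contains one of degrees at most $D^{2e}$.
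\end{lemma}

\begin{proof}
If $V(\mathfrak b)$ is empty, take $h_i=y_i$. Otherwise let $V\subseteq\PP^e$ be its closure. The degrees of the irreducible components of $V$ add up to at most $D^e$, by the refined B\'ezout theorem \cite[Example 12.3.1]{Fulton}. In general coordinates, $V$ misses the linear space $x_0=z_1=\dots=z_{e-k}=0$ of dimension $k-1$. Hence the projection to the coordinates $(x_0:z:y_i)$ is a morphism on $V$, and its image misses the point $(0:0:1)$.

An irreducible projective variety is cut out by hypersurfaces of degree at most its own. So the image lies on a hypersurface of degree at most $D^e$ which misses $(0:0:1)$. Its normalized affine equation is the required $h_i$. The second assertion follows from \eqref{eq:NS}.
\end{proof}

The next lemma takes the place of an Artin-Rees estimate. Its hypothesis concerns all the cohomology in nonnegative degrees, and this is what makes a singly exponential bound possible.

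\begin{lemma}\label{lem:cut}
Let $Q$ be a bounded complex of finite free $A$-modules of total rank at most $\gamma$, with entries of degree at most $e$, and let $D\geq e\gamma$. Let $1\leq k\leq e$, and assume that $H^j(Q)$ is supported in dimension at most $e-k$ for all $j\geq0$. Then there is a monic system $h_1,\dots,h_k$ of degrees at most $D^{2e}$ such that
\[
 H^0(Q)\longrightarrow H^0(Q\otimes_AB),\qquad B=A/(h_1,\dots,h_k),
\]
is injective.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the supports of the $H^j(Q)$, $j\geq0$. Let $r_j$ be the rank of $\partial^j\colon Q^j\to Q^{j+1}$, let $\mathfrak b_j$ be its ideal of $r_j\times r_j$ minors, and put $\mathfrak b=\prod_{j\geq-1}\mathfrak b_j$. This ideal is generated in degree at most $e\gamma\leq D$.

Outside $Z$, the complex $Q$ is exact in degrees $\geq0$. Since it is bounded above, descending induction shows that $\coker\partial^j$ is locally free there for all $j\geq-1$. Hence $V(\mathfrak b)\subseteq Z$. By Lemma~\ref{lem:monic}, $\mathfrak b$ contains a monic system $h_1,\dots,h_k$ of degrees at most $D^{2e}$.

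By Cramer's rule, $\mathfrak b_j$ annihilates the torsion submodule of $\coker\partial^j$. For $j\geq-1$, this submodule contains $H^{j+1}(Q)$. If two ring elements act as zero on the outer terms of a distinguished triangle, their product acts as zero on the middle term. Applying this to the truncation triangles, we see that $\mathfrak b$ acts as zero on the object $T=\tau^{\geq0}Q$ of $D(A)$.

Write $\mathsf K(h_i)=[A\xrightarrow{h_i}A]$ in degrees $-1$ and $0$. Since $h_i$ acts as zero on $T$, the natural map $T\to T\otimes\mathsf K(h_i)$ has a retraction. Applying these retractions one after another gives a retraction of
\[
 T\longrightarrow T\otimes\mathsf K(h_1)\otimes\dots\otimes\mathsf K(h_k)\simeq T\otimes^L_AB .
\]
Thus $H^0(Q)=H^0(T)\to H^0(T\otimes^L_AB)$ is injective. This map factors through $H^0(Q\otimes_AB)$, which proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:3}

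We prove a statement about complexes which is stable under the inductive step, and then specialize it to a presentation of $S/I$. Multiplication by an element of $\mathfrak c$ is replaced by an arbitrary endomorphism, on which no degree bound is imposed.

\begin{theorem}\label{thm:tensor}
Let $A$ be a polynomial ring in $e\geq1$ variables over an algebraically closed field of characteristic zero, and let $P$ be a complex of size at most $\beta$, where $\beta\geq2^e$ is an integer. Let $\theta$ be a chain endomorphism of $P$, let $k\geq1$, and let $\mu_1,\dots,\mu_k\in H^0(P)$ be killed by a power of $\theta$. Then
\[
 \theta^N\mu_1\otimes\dots\otimes\theta^N\mu_k=0\quad\text{in }H^0(P^{\otimes k})
\]
for every
\[
 N\geq\beta^{\,3e(18e^3)^{\lceil e/k\rceil-1}} .
\]
\end{theorem}

\begin{proof}
If the conclusion holds for one $N$, it holds for all larger ones, by applying $\theta^{\otimes k}$. We fix $k$ and argue by induction on $\ell=\lceil e/k\rceil$.

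\emph{Step 1: Lifting the classes.}
Apply the construction of Section~\ref{subsec:flat} to $\partial\colon P^{-1}\to P^0$. On $Y$, consider the complex of vector bundles
\[
 \cT=[\,\pi^*P^{-1}\longrightarrow\cB\,]
\]
in degrees $-1$ and $0$. It is a subcomplex of $\pi^*P$, it is stable under $\theta$, and $\cT\simeq\cK[1]$ by \eqref{eq:KB}. Put
\[
 P'=R\Gamma(Y,\cT)\simeq R\Gamma(Y,\cK)[1],\qquad
 Q=R\Gamma(Y,\cT^{\otimes k})\simeq R\Gamma(Y,\cK^{\otimes k})[k].
\]
Let $\theta'$ be the endomorphism of $P'$ induced by $\theta$.

Choose cocycles $v_i\in P^0$ representing $\theta^{N_0}\mu_i$, where $N_0=\beta+\beta^{2e}\leq\beta^{3e}$. Since $H^0(P)\subseteq\coker\partial$, Lemma~\ref{lem:valuative} gives $v_i\in H^0(Y,\cB)$. So $v_i$ defines a chain map $\cO_Y\to\cT$, and hence a class $\mu_i'\in H^0(P')$. By hypothesis, $\theta^av_i=\partial w_i$ for some $a$ and some $w_i\in P^{-1}$. As $w_i$ is a global section of $\cT^{-1}$, we conclude that
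\begin{equation}\label{eq:stilltorsion}
 (\theta')^a\mu_i'=0 .
\end{equation}

Since $R\pi_*\cO_Y=\cO_X$, the cup product and the inclusion $\cT\subseteq\pi^*P$ give morphisms
\begin{equation}\label{eq:cup}
 (P')^{\otimes k}\longrightarrow Q\longrightarrow R\Gamma(Y,\pi^*P^{\otimes k})\simeq P^{\otimes k}
\end{equation}
in $D(A)$, the tensor products being derived. For $N'\geq0$, let $\eta_{N'}\in H^0(Q)$ be the image of $(\theta')^{N'}\mu_1'\otimes\dots\otimes(\theta')^{N'}\mu_k'$. It is represented by the section $\theta^{N'}v_1\otimes\dots\otimes\theta^{N'}v_k$, so it maps to
\[
 \theta^{N_0+N'}\mu_1\otimes\dots\otimes\theta^{N_0+N'}\mu_k\in H^0(P^{\otimes k}).
\]
It therefore suffices to show that $\eta_{N'}=0$ for a suitable $N'$.

\emph{Step 2: The support of the product.}
Let $Z\subseteq X$ be the closed set over which the fibres of $\pi$ have dimension at least $k$. Its preimage is a proper closed subset of $Y$. Hence $Z$ is empty if $e\leq k$, and $\dim Z\leq e-k-1$ otherwise. By the theorem on formal functions, the modules
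\[
 H^j(Q)=H^{j+k}(Y,\cK^{\otimes k}),\qquad j\geq0,
\]
are supported on $Z$. If $\ell=1$, then $H^0(Q)=0$, and the theorem holds with $N=N_0$. From now on assume $\ell\geq2$, so that $1\leq k<e$.

By Lemma~\ref{lem:size}, we may take $P'$ and $Q$ to be bounded free complexes of total rank at most $\gamma=\beta^{8e}$, with entries of degree at most $e$. Then $\theta'$ and the morphisms \eqref{eq:cup} are represented by chain maps. Apply Lemma~\ref{lem:cut} to $Q$ with $D=\beta^{9e}\geq e\gamma$. We obtain coordinates $A=A'[y_1,\dots,y_k]$ and a monic system of degrees at most $\beta^{18e^2}$, with quotient ring $B$, such that
\begin{equation}\label{eq:inject}
 H^0(Q)\hookrightarrow H^0(Q\otimes_AB).
\end{equation}

\emph{Step 3: Eliminating $k$ variables.}
Regard $P''=P'\otimes_AB$ as a complex of free $A'$-modules. Its total rank is at most $\beta^{8e+18e^2k}$, and its entries have degree at most $e+k\beta^{18e^2}$. As $k\leq e-1$, its size is at most
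\[
 \beta'=\beta^{18e^3}.
\]
The endomorphism $\theta''=\theta'\otimes1$ is $A'$-linear. By \eqref{eq:stilltorsion}, a power of it kills the images $\mu_i''\in H^0(P'')$ of the $\mu_i'$. The ring $A'$ has $e-k\geq1$ variables, and $\lceil(e-k)/k\rceil=\ell-1$. The induction hypothesis therefore gives
\[
 (\theta'')^{N'}\mu_1''\otimes\dots\otimes(\theta'')^{N'}\mu_k''=0
 \quad\text{in }H^0(P''\otimes_{A'}\dots\otimes_{A'}P'')
\]
for
\[
 N'=(\beta')^{3(e-1)(18e^3)^{\ell-2}}=\beta^{\,3(e-1)(18e^3)^{\ell-1}} .
\]
Under the chain maps
\[
 P''\otimes_{A'}\dots\otimes_{A'}P''\longrightarrow
 P''\otimes_B\dots\otimes_BP''=(P')^{\otimes k}\otimes_AB
 \longrightarrow Q\otimes_AB,
\]
this class goes to the image of $\eta_{N'}$. By \eqref{eq:inject}, $\eta_{N'}=0$. Finally,
\[
 N_0+N'\leq2N'\leq\beta^{\,3e(18e^3)^{\ell-1}},
\]
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
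The hypotheses are preserved by extension of the ground field, and the conclusion descends by faithful flatness. So we may assume that $K$ is algebraically closed. Put $e=n+1$ and $\ell=\lceil e/k\rceil$.

Choose a Noether normalization $A\subseteq S$ generated by $e$ linear forms. Since $S$ is Cohen-Macaulay, it is free over $A$ of rank $\delta$. The quotient $S/A_+S$ is a standard graded algebra of length $\delta$, so a homogeneous basis of $S$ has degrees at most $\delta-1$. The ideal $I$ is generated by $m\leq\dim_KS_{\leq d}\leq\delta(d+1)^e$ forms of degree at most $d$. Let
\[
 P=[\,S^m\longrightarrow S\,]
\]
be the resulting presentation of $S/I$, placed in degrees $-1$ and $0$. As a complex of free $A$-modules, it has total rank $\delta(m+1)$ and entries of degree at most $d+\delta-1$. Its size is thus at most $\beta=(2d\delta)^{2e}$, and $\beta\geq2^e$.

Let $t\in\mathfrak c$ and $g_1,\dots,g_k\in I:\mathfrak c^\infty$. Multiplication by $t$ is a chain endomorphism of $P$, and a power of it kills the classes of the $g_i$ in $H^0(P)=S/I$. We apply Theorem~\ref{thm:tensor} and then the multiplication map
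\[
 H^0(P^{\otimes k})=S/I\otimes_A\dots\otimes_AS/I\longrightarrow S/I .
\]
This gives $t^{kN_1}g_1\cdots g_k\in I$ for $N_1=\beta^{3e(18e^3)^{\ell-1}}$. Since $k\leq e\leq\beta$,
\[
 kN_1\leq\beta^{4e(18e^3)^{\ell-1}}=(2d\delta)^{8e^2(18e^3)^{\ell-1}}\leq(2d\delta)^{(3e)^{3\ell}}=N .
\]
Hence $t^Ng_1\cdots g_k\in I$ for all $t\in\mathfrak c$. In characteristic zero, polarization shows that the elements $t^N$ generate $\mathfrak c^N$. This proves the theorem.
\end{proof}

\section{Corollaries of Theorem~\ref{thm:main}}\label{sec:4}

We return to an ideal $I=(f_1,\dots,f_m)$ of $K[x_1,\dots,x_n]$. Let $S=K[x_0,\dots,x_n]$, and let $J\subseteq S$ be generated by the homogenizations of the $f_i$. If $g\in I$ has homogenization $G$, then $G\in J:x_0^\infty$, and
\begin{equation}\label{eq:homog}
 \rho(g)\leq\deg g+a\quad\Longleftrightarrow\quad x_0^aG\in J .
\end{equation}
In both proofs below, $g=g_1\cdots g_k$ with $g_j\in I$, and $G_j$ is the homogenization of $g_j$.

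\begin{proof}[Proof of Corollary~\ref{cor:affine}]
Apply Theorem~\ref{thm:main} to $J$, with $\delta=1$ and $\mathfrak c=(x_0)$. It gives $x_0^NG_1\cdots G_k\in J$, and \eqref{eq:homog} yields the first assertion. For the second, note that $\lceil(n+1)/k\rceil\leq\lceil1/\varepsilon\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
By \eqref{eq:homog} we may assume that $K$ is algebraically closed. Lemma~\ref{lem:monic} gives a monic system of $n-s$ polynomials in $\sqrt I$ of degrees at most $d^n$. Let $H_1,\dots,H_{n-s}$ be their homogenizations. Then $x_0H_i\in\sqrt J$, so \eqref{eq:NS} gives
\[
 x_0^\nu H_i^\nu\in J,\qquad\nu=d^{n+1}.
\]
The ring $S'=S/(H_1^\nu,\dots,H_{n-s}^\nu)$ is a standard graded complete intersection of dimension $s+1$. Its multiplicity $\delta$ is at most $d^{(2n+1)n}$, so $2d\delta\leq(2d)^{4n^2}$.

Put $E=(3s+3)^{3\lceil(s+1)/k\rceil}$. Theorem~\ref{thm:main}, applied to $JS'$ and $\mathfrak c=x_0S'$, shows that
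\[
 x_0^NG_1\cdots G_k\in J+(H_1^\nu,\dots,H_{n-s}^\nu),\qquad N=(2d)^{4n^2E}.
\]
Hence $x_0^{N+\nu}G_1\cdots G_k\in J$. Since $N+\nu\leq2N\leq(2d)^{5n^2E}$, the corollary follows from \eqref{eq:homog}.
\end{proof}

Hickel's theorem applies to products of elements of the integral closure of $I$. The following standard example shows that Corollary~\ref{cor:affine} admits no such extension.

\begin{example}\label{ex:BS}
Let $I=(x_1^n,\dots,x_n^n)$ and $g=x_1\cdots x_n$. Then $g^n\in I^n$, so $g$ is integral over $I$, but $g^{n-1}\notin I$. In the proof of Theorem~\ref{thm:tensor}, integral dependence would be enough to define the classes $\mu_i'$. Actual membership enters through \eqref{eq:stilltorsion}, which is what allows the factors to be used again.
\end{example}

\section{Lower bounds}\label{sec:5}

We use the theorem of Mayr and Meyer \cite{MM} in the following form; see \cite{BS,Swanson} for the version with variable $d$. There are absolute constants $c_0>0$ and $n_0$ such that, for all $n'\geq n_0$ and $d\geq5$, there are binomials $f_1,\dots,f_m$ of degree at most $d$ in $n'$ variables, without constant terms, and a linear form $g_0\in(f_1,\dots,f_m)$ with
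\begin{equation}\label{eq:MM}
 \rho(g_0)>d^{\,2^{c_0n'}} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c=\min\{c_0/2,1/n_0\}$ and $n'=\lfloor n/k\rfloor$. Then $n'\geq n_0$ and $c_0n'\geq cn/k$. Let $R$ be the polynomial ring in $n'$ variables, and choose $f_i$ and $g_0$ as in \eqref{eq:MM}. After decreasing $c_0$ and increasing $n_0$ at the outset, we may assume that $D=\rho(g_0)-1$ is at least $d^{2^{c_0n'}}$.

By the definition of $\rho$, there is a linear functional $\lambda\colon R\to K$ with $\lambda(g_0)=1$ which vanishes on every product $qf_i$ of degree at most $D$. Subtracting a multiple of evaluation at the origin, we may also assume $\lambda(1)=0$.

In $R^{\otimes k}$, a polynomial ring in at most $n$ variables, consider the copies $f_i^{(j)}$ of the $f_i$ for $1\leq j\leq k$. The linear form
\[
 g=g_0^{(1)}+\dots+g_0^{(k)}
\]
lies in the ideal they generate. Put $\Lambda=\lambda^{\otimes k}$. Since $\lambda(1)=0$, the only term in the expansion of $g^k$ which survives $\Lambda$ is the one involving every copy. Thus $\Lambda(g^k)=k!\neq0$.

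Now let $w$ be a monomial with $\deg(wf_i^{(j)})\leq D+k-1$. If $w$ involves no variable from some copy other than the $j$-th, then $\Lambda(wf_i^{(j)})=0$ because $\lambda(1)=0$. Otherwise the $j$-th tensor factor of $wf_i^{(j)}$ is a multiple of $f_i$ of degree at most $D$, and again $\Lambda(wf_i^{(j)})=0$. It follows that
\[
 \rho(g^k)\geq D+k\geq k+d^{\,2^{cn/k}} .
\]
Adjoining the unused variables does not change $\rho(g^k)$, since they may be set equal to zero in any representation.
\end{proof}

\begin{remark}
The proof of the upper bound uses resolution of singularities and the Kawamata-Viehweg theorem. We do not know whether Corollary~\ref{cor:affine} holds in positive characteristic. The lower bound for $N(n,d,k)$ holds over every field, with $g_0^{(1)}\cdots g_0^{(k)}$ in place of $g^k$.
\end{remark}

\end{document}
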